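\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2cm,a4paper]{geometry}
\usepackage{enumerate}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\bx{{\boldsymbol x}}
\newcommand{\ngl}{\mathfrak n}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{Con}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{problem}[theo]{Problem}

\title[Sample Variance in Classical Probability]{Sample Variance in Classical Probability:\\ a Counterexample to the $\chi^2$-Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 62E10. Secondary: 60E05, 42A75, 46L54.}
\keywords{Sample variance, chi-square distribution, characterization of the normal law, almost periodic functions}

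\begin{document}

\begin{abstract}
The $\chi^2$-conjecture, which goes back to Kagan, Linnik and Rao, asserts that i.i.d.\ random variables $X_1,\dots,X_n$ are normal as soon as $Q_n=\sum_{i=1}^n(X_i-\overline X)^2$ has the $\chi^2$-distribution with $n-1$ degrees of freedom. Ejsmont and Lehner settled its analogue in free probability. We show that the conjecture itself is false for every sufficiently large $n$. The counterexamples have entire, log-concave densities whose ratio to the normal density is almost periodic and uniformly as close to $1$ as we please.
\end{abstract}
\maketitle

\section{Introduction}

Exact inference about the variance of a normal population rests on the fact that the sample variance has a $\chi^2$-distribution. Whether any other population has this property is the subject of the following conjecture, see \cite[p.~466]{KLR} and \cite[Conjecture~1.2]{EL}.

\begin{Con}\label{conj}
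Fix $n\ge2$ and let $X_1,\dots,X_n$ be i.i.d.\ real random variables of variance $1$. If $Q_n=\sum_{i=1}^n(X_i-\overline X)^2$ has the distribution $\chi^2(n-1)$, then $X_1$ is normal.
\end{Con}

Ruben \cite{R74} proved this for $n=2$, and for every $n$ when $X_1$ is symmetric. He then showed \cite{R75} that symmetry is not needed if the hypothesis holds for two different sample sizes; a short proof is due to Bondesson \cite{B}. Golikova and Kruglov \cite{GK} treated infinitely divisible variables. To our knowledge the conjecture has not been decided for any $n\ge3$.

Ejsmont and Lehner \cite{EL} solved the corresponding problem for free random variables. Their main theorem says that $Q_n$ has a free $\chi^2$-distribution exactly when the free cumulants of $X_1$ of orders $4,6,8,\dots$ vanish. The underlying cancellation of odd cumulants was studied further in \cite{EL2}. Thus the free problem has solutions other than the semicircle law. They have no classical counterpart, since by Cram\'er's theorem a law whose classical cumulants of these orders vanish is normal.

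In the present paper we pass from the free analogue to the original conjecture and show that it fails as well, for all large $n$. We multiply the normal density by an almost periodic function. Perturbations by periodic factors were used for other purposes by Bobkov, Chistyakov and G\"otze \cite{BCG}. In our case the condition on $Q_n$ becomes an infinite system of polynomial equations for the Fourier coefficients, which we solve by the contraction principle in a suitably weighted $\ell^1$-space.

The paper is organized as follows. Section 2 contains the main result and its reduction to this system. In Section 3 we construct the frequencies and the weights, and in Section 4 we determine the dominant terms of each equation. The main theorem is proved in Section 5. In Section 6 we return briefly to the free case and discuss small sample sizes, which remain open.

\section{Preliminaries and statement of the main result}

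\subsection{Basic Notation}
We write $\varphi$ for the standard normal density and put
$$
\nu=n-1,\qquad \gamma=\sqrt{\nu/n},\qquad
Q(\bx)=\sum x_i^2-\frac1n\Bigl(\sum x_i\Bigr)^2\quad(\bx\in\R^n).
$$
The number $\sqrt{Q(\bx)}$ is called the \emph{radius} of $\bx$.

\subsection{The main result}

\begin{theo}\label{main}
There is an integer $n_0$ with the following property. For every $n\ge n_0$ and $\delta>0$ there is a non-normal probability density $f=(1+\psi)\varphi$ of variance $1$ such that
\begin{enumerate}[(i)]
\item $\psi$ is entire and almost periodic, and $|\psi(s)|\le\delta$ for $|\operatorname{Im}s|\le1/\delta$;
\item if $X_1,\dots,X_n$ are independent with density $f$, then $Q_n$ has exactly the distribution $\chi^2(n-1)$.
\end{enumerate}
In particular, Conjecture~\ref{conj} is false for every $n\ge n_0$.
\end{theo}

Hence the additional hypotheses in \cite{R74,R75,B,GK} cannot be dropped. Nor can they be replaced by smoothness, Gaussian tails or log-concavity, since Cauchy's estimates give $(\log f)''\le-\frac12$ for small $\delta$.

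\begin{cor}
For $n\ge n_0$ there is a non-normal probability density whose $L^n$-norm under the heat flow equals that of $\varphi$ at all times.
\end{cor}
\begin{proof}
If $\varphi_s$ is the centred normal density of variance $s$, then
$$
\E e^{-Q_n/2s}=\sqrt n\,(2\pi s)^{\nu/2}\int(f*\varphi_s)^n.\qedhere
$$
\end{proof}

\subsection{A Fourier criterion}
For an absolutely summable function $a:\R\to\C$ and $R\ge0$ put
\begin{equation}\label{T}
T_a(R)=\sum_{Q(\bx)=R^2}a(x_1)\cdots a(x_n)\,e^{-N(x_1+\dots+x_n)^2},
\end{equation}
where $N>0$ is a parameter.

\begin{lemm}\label{fourier}
Suppose that $a(0)=1$, $a(-x)=\overline{a(x)}$, $\sum_{x\ne0}|a(x)|<1$, and $T_a(R)=0$ for all $R>0$. Then the probability density proportional to $\varphi(s)\sum_xa(x)e^{i\sqrt{2nN}xs}$ satisfies Theorem~\ref{main}(ii).
\end{lemm}
\begin{proof}
Let $\Gamma$ be a standard normal vector in $\R^n$ and let $\theta$ be a bounded Borel function. Splitting $\Gamma$ into its components parallel and orthogonal to $(1,\dots,1)$, we get
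$$
\E\bigl[\theta(Q(\Gamma))e^{i\sqrt{2nN}\langle\bx,\Gamma\rangle}\bigr]=e^{-N(\sum x_i)^2}\,\tilde\theta(Q(\bx))
$$
for a bounded function $\tilde\theta$ with $\tilde\theta(0)=\E\theta(Q(\Gamma))$. Multiply by $\prod a(x_i)$ and sum over $\bx$. This shows that $\E\theta(Q_n)$ is a fixed multiple of $\E\theta(Q(\Gamma))$, and $\theta=1$ shows that the multiple is $1$.
\end{proof}

\subsection{Plan of the construction}
We shall have $|a(x)|\lesssim e^{-Nu(x)}$ with $N$ large. Each sum \eqref{T} is then governed by the vectors which minimize $\sum u(x_i)+(\sum x_i)^2$. We let $u(x)/x^2$ decrease slowly, so that for large $R$ these vectors have one large entry balanced by $\nu$ small ones.

We prescribe $a$ on a discrete set of \emph{basic} frequencies. Their phases are powers of $i$, arranged so that the dominant terms cancel against their complex conjugates. For each $R$ we then add one small correction in order to solve the equation $T_a(R)=0$. Usually the correction is the large entry of a dominant vector.

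This alone is not enough. If a basic frequency is the large entry, then a relative error near one of the small entries is passed on undiminished to the next scale. We remove such errors by a second kind of correction, the \emph{control} frequencies, which occur as small entries.

\section{Frequencies and weights}

\subsection{Constants and auxiliary functions}
Put $\kappa=10^{-4}$. The other constants are chosen in the following order: a large absolute constant $A$; an integer $C_0=C_0(A)$, fixed in the proof of Proposition~\ref{nodes}; the numbers $r_0=75(C_0+1)$ and $\eta=\kappa/(100r_0)$; a small $\varepsilon\le1/A$; then $\nu$; and finally $N$. Constants in $O(\cdot)$ are absolute, while those in $O_*(\cdot)$ may depend on $A$ and $\varepsilon$. The symbol $o(\cdot)$ refers to $\nu\to\infty$ and is uniform in all frequencies and radii.

Define the even functions
\begin{gather*}
g(x)=\frac{\log(\nu+x^2)}{\log\nu},\qquad L=\frac\varepsilon g,\qquad q(x)=x^2L(x),\qquad \beta=\frac\varepsilon{g^2},\qquad p=\frac{100}\beta,\\
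H=e^{(g-2\nu^2)_+/\nu},\qquad G=pH,\qquad \mu=\kappa H^2\Bigl(1+\frac1g\Bigr),\qquad\tau=\eta H^2p^{-5r_0}.
\end{gather*}
The function $q$ is an increasing concave function of $x^2$. By differentiation, and since $1\le g(\nu x)-g(x)\le2$ for $x\ge1$,
\begin{equation}\label{q}
q'=2x(L+o(\beta)),\quad q''=2L+o(\beta),\quad
\tfrac12\beta(x)\le L(x)-L(\nu x)\le2\beta(x)\ \ (x\ge1).
\end{equation}
When $x$ is multiplied by $\nu$, the functions $\beta,p,G$ change by bounded factors and $H$ changes by a factor $1+o(1)$.

A quantity is \emph{negligible} at the scale $x$, and denoted by $\ngl$, if it remains $o(1)$ after multiplication by any fixed power of $G(x)$. For example, every negative power of $\nu+x^2$ is negligible. So is the variation of $L$, $H$ and $\mu$ over a distance $O(G)$.

Let $b_0=0$, $b_1=1$ and $b_2=\sqrt2/\gamma$. Put $\Phi=F+q$, where $F$ is even and piecewise linear with corners at $0,\pm1,\pm b_2$. We require $F(0)=0$, $F(1)=A$, $F'=2.7A$ on $(b_2,\infty)$, and
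\begin{equation}\label{b2}
\Phi(b_2)+b_2^2=2\Phi(1).
\end{equation}
Then $F(b_2)=2A+O(1)$, the slope of $F$ on $(1,b_2)$ lies between $2.4A$ and $2.5A$, and $\Phi$ is convex. At corners we use right derivatives. Set
\begin{equation}\label{lambda}
Y(\xi)=\frac{\Phi'(\xi)+2n\xi}\nu,\qquad
\lambda(\xi,S)=\frac{\Phi'(\xi)+2M}{2(\xi-M/n)},\quad\text{where }M=\xi-S.
\end{equation}
For $k\ge b_2$ define $X(k)$ by $Y(X(k))=\Phi'(k)+2nk$, that is, $2n(X-\nu k)=\nu\Phi'(k)-\Phi'(X)$. By \eqref{q} we have $X(k)=\nu k+O(A+\beta k)$, and hence
\begin{equation}\label{Lambda}
\Lambda(k):=\lambda(X(k),\nu k)=L(\nu k)+o(\beta(k)).
\end{equation}

\subsection{Cells and nodes}
We shall divide $[0,\infty)$ into \emph{cells} $[b_j,b_{j+1}]$. Each cell $C=[b,b']$ is divided by \emph{nodes} into $p_C$ steps of equal length $h_C$. The first two cells consist of one step each, and all the others satisfy
$$
G(b)\le b'-b\le2G(b),\qquad 1.2H(b)\le h_C\le1.201H(b).
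$$
We number the nodes consecutively, starting from $\ind0=0$, and extend $\ind$ linearly between them. The negative half-line is treated by reflection, with $\ind(-x)=-\ind x$.

Let $K$ be the even function which equals $\Phi$ at the endpoints of the cells and satisfies $K''=2\lambda_C$ inside $C$, where $\lambda_C=\Lambda(\max(b,b_2))$.

\begin{lemm}\label{K}
We have $0\le K-\Phi=O(HG)$ and $K'-\Phi'=O(H)$. The function $K$ is convex, and $K'$ jumps by at least $20H$ at every endpoint of a cell.
\end{lemm}
\begin{proof}
Beyond $b_2$, formulas \eqref{q} and \eqref{Lambda} give $0.9\beta\le\Phi''-K''\le5\beta$ inside each cell. So $K-\Phi$ is concave there, and its slopes at the two ends have moduli between $40H$ and $600H$. On the first two cells $0<\Phi''-K''=O(\varepsilon)$. The jumps at $0,1,b_2$ are supplied by $F$.
\end{proof}

For $\xi\ge0$ define $k_*(\xi)$ and $t(\xi)$ by
$$
Y(\xi)\in\partial K(k_*)+2nk_*,\qquad t(\xi)=\nu\ind k_*(\xi),
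$$
where $\partial K$ is the subdifferential. The function $k_*$ is nondecreasing and $O(1/\nu)$-Lipschitz, and $k_*(\xi)\le2\xi/\nu$. Thus $t(\xi)$ depends only on cells far to the left of $\xi$, which permits a recursive construction. While $k_*$ moves inside a cell $C$ we have $t'=(1+o(1))/h_C$. At an endpoint, $k_*$ stays constant for an interval of $\xi$ of length $O(AH)$.

\begin{defi}
A cell $[b,b']$ is \emph{remote} if $g(b)\ge\nu^2$. A node $x\ge A^2$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}[(a)]
\item $k_*(x)$ is interior to a cell $C=[b,b']$, called the \emph{parent} of $x$.
\item $t(x)$ is within $\frac14$ of an integer $\iota(x)$, and $\iota(x)-\ind x$ is odd.
\item If $C$ is remote, write $\iota(x)-\nu\ind b=mp_C+r$ with $0\le r<p_C$, and put $z=z(x)=b+rh_C$. Then $r\ne0$, the number $t(z)$ is within $\frac14$ of an integer $\iota(z)$, and $\iota(z)-\ind z$ is even.
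\end{enumerate}
\end{defi}

\begin{prop}\label{nodes}
The cells, the nodes and a symmetric set $P$ of nodes containing all endpoints of cells can be chosen so that:
\begin{enumerate}[(i)]
\item every $x\in P$ with $\ind x>3$ is admissible;
\item the map $x\mapsto z(x)$ is injective on the points of $P$ with a remote parent;
\item for every cell $C=[b,b']$ and integer $0\le m\le\nu p_C$, the number $\nu b+mh_C$ is a sum of $\nu$ elements of $P\cap C$, at most $r_0$ of which are interior to $C$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: the steps.} Fix five \emph{colours} $\rho_1,\dots,\rho_5\in[1.2,1.201]$ such that $1,\sqrt2$ and the numbers $1/\rho_i$ are linearly independent over $\mathbb Q$. A cell starting at $b\ge b_2$ receives a colour $\rho$ and the step $\rho H(b)$. The image under $k_*$ of an interval of length $6G$ meets at most two cells, and the image of these meets at most two more. We give each new cell a colour different from those of these four cells. This choice can be made one cell in advance.

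\emph{Step 2: admissible points are frequent.} Call an indexed point $x$ \emph{centred} if it is admissible, $k_*$ is strictly increasing on $[x-3H,x+3H]$, and the points $x\pm h$ with indices $\ind x\pm1$ are admissible for all $h\in[1.19H,1.21H]$. We claim that, for a suitable $C_0=C_0(A)$, any $C_0$ consecutive nodes of a new cell include a centred one.

Let $h$ be the step of the new cell, $h'$ that of the parent and, in the remote case, $h''$ that of the cell containing $k_*(z(x))$. Discard the points below $A^2+3$, and the points near which $k_*(x)$ or $k_*(z(x))$ is an endpoint or the remainder $r$ returns to zero. If $C_0$ is large, at least $C_0/20$ consecutive nodes survive. Along them the pair
$$
\bigl(t(x)-\ind x,\ t(z(x))-\ind z(x)\bigr)\pmod 2
$$
follows, up to $10^{-3}+o(1)$, an orbit of the rotation by $(h/h'-1,\ h/h''-h/h')$. Here $z(x)$ is computed from the integer nearest to $t(x)$, and the second coordinate is omitted if the parent is not remote.

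Up to $o(1)$ there are finitely many such rotations. By the choice of colours and Kronecker's theorem they are all minimal. So for large $C_0$ the pair comes within $0.01$ of $(1,0)$. Such a point is centred. Indeed, a step of length between $1.19H$ and $1.21H$ changes $t$ by a number within $0.22$ of $1$, or of $3$ if the parent is $[1,b_2]$. In the remote case it moves $z$ to the adjacent node, which changes the second coordinate by at most $10^{-3}$.

\emph{Step 3: the set $P$.} Each new endpoint $b'$ is chosen among the centred nodes in $[b+G(b),b+2G(b)]$. There are at least $p/(2C_0)$ candidates. Put $d=\lfloor p^{1/5}/2\rfloor$ and
$$
B=\{jd^l:1\le j\le d,\ 0\le l\le4\}.
$$
To each candidate attach a \emph{cluster}. It consists of the candidate, its two neighbours, and, on each side and for each $j\in B$ with $j>C_0$, a centred node at a distance of between $j-C_0$ and $j$ steps. The point $b_2$ receives such a cluster on its right side only. The set $P$ consists of $0,\pm1$, the clusters of the chosen endpoints, and their reflections. This gives (i).

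Every integer $0\le r\le p_C$ is a sum of at most $75$ elements of $B$. It is therefore a sum of at most $r_0$ distances, counted in steps, from a given endpoint of $C$ to points of its cluster in $C$. If $m=jp_C+r\le\nu p_C/2$ with $0\le r<p_C$, take $j$ copies of $b'$, represent $r$ using the cluster of $b$, and fill up with copies of $b$. For larger $m$ exchange the two ends. This gives (iii), which is trivial for the first two cells.

\emph{Step 4: injectivity.} Here $p\ge\nu^4$. A cluster has $O(p^{1/5})$ points and spans at most $p/16$ steps. Its points have distinct values of $\iota$, hence distinct values of $z$. A cell is the parent of points in $O(\nu)$ clusters, so $O(\nu p^{1/5})$ relevant values of $z$ have already been used. Each of them corresponds to $O(1)$ values of $\iota$ in the present range. It therefore excludes $O(C_0)$ candidates for each position in the cluster. In total $O(C_0\nu p^{2/5})=o(p)$ candidates are excluded, and we choose one of the others.
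\end{proof}

The nodes $\pm z(x)$ in (ii) are called \emph{holes}, and $Z$ denotes the set of holes. They lie in remote cells. The parity conditions show that $Z\cap P=\emptyset$.

\subsection{Channels and weights}
We define an even \emph{penalty} $\pi$ on $P\cup Z$. It vanishes at holes and at endpoints of cells. At the points of $P$ interior to $C=[b,b']$ we choose values in $[\eta H(b)^2,2\eta H(b)^2]$ such that every nontrivial integer combination of them, with coefficients of $\ell^1$-norm at most $4r_0$, has modulus at least $\tau(b)$. The values can be chosen one at a time, since each has to avoid at most $(4p+1)^{4r_0}$ intervals of length $2\tau$.

Given an integer $\iota\ge0$, consider the multisets of $\nu$ points of $P$ which lie in a single cell and have index sum $\iota$. By Proposition~\ref{nodes}(iii), their least total penalty $\Pi(\iota)$ satisfies
\begin{equation}\label{Pi}
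\Pi(\iota)\le2r_0\eta H^2=\kappa H^2/50.
\end{equation}
Such a multiset is determined by its interior points, and one with more than $2r_0$ interior points has penalty at least $\Pi(\iota)+\eta H^2$. So the minimizer is unique, and every other multiset has penalty at least $\Pi(\iota)+\tau$. We call the minimizer the \emph{channel} $\iota$, and denote the sum of its elements by $S_\iota$.

For $x\ne0$ put
$$
w(x)=K(\max(1,|x|))+\mu(x)+\min\Bigl\{H(x)^2,\ \min_{0\ne z\in P\cup Z}\bigl(\pi(z)+10H(x)|x-z|\bigr)\Bigr\}.
$$
Every frequency will carry one of three labels, which determines its weight $u$:
$$
\begin{array}{lll}
\text{basic:}&x\in P,&u(x)=K(x)+\pi(x);\\
\text{ordinary:}&x\ne0,&u(x)=w(x);\\
\text{control:}&|x-z|\le H(z)/100\text{ for some }z\in Z,\quad&u(x)=w(x)-\mu(x)/4.
\end{array}
$$
Ordinary and control frequencies are called \emph{corrections}. For a basic $x\ne0$ we have $u(x)=w(x)-\mu(x)$. For every label $0\le u-\Phi=O(HG)$, and $u(x)\ge\Phi(\max(1,|x|))$ if $x\neq0$. On $[1,\infty)$ the function $w-\Phi$ has slopes $O(H)$. The \emph{weight} of a labelled vector is
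$$
U(\bx)=\sum u(x_i)+\Bigl(\sum x_i\Bigr)^2.
$$

\section{Vectors of almost minimal weight}

\subsection{Configurations}
Up to order and a common sign, a nonzero vector has the form $(\xi,-k_1,\dots,-k_\nu)$ with $\xi\ge|k_i|$. When the \emph{slots} $k_i$ are labelled, we call it a \emph{configuration} and put
$$
S=\sum k_i,\qquad \bar k=S/\nu,\qquad M=\xi-S,\qquad J=w(\xi)+\sum u(k_i)+M^2.
$$
Thus $J=U$ if $\xi$ is labelled ordinary. The radius is given by
\begin{equation}\label{radius}
R^2=\xi^2+\sum k_i^2-M^2/n=\gamma^2(\xi+\bar k)^2+D,\qquad D=\sum(k_i-\bar k)^2.
\end{equation}
Let $W(R)$ be the infimum of $J$ over the configurations of radius $R$. A configuration is \emph{good} if $J\le W(R)+3\kappa H(R)^2$. It is a \emph{channel configuration} if its slots are basic and form a channel.

Let $x\in P$ have a remote parent $[b,b']$, and let $m$ be as in the definition of $z(x)$. A \emph{control configuration} of $x$ has the basic entry $\xi=x$, $m$ basic slots equal to $b'$, $\nu-m-1$ basic slots equal to $b$, and one control slot $z(x)+s$. Its slots have the sum $S_{\iota(x)}+s$.

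We study good configurations by changing some slots and adjusting $\xi$ so that $R$ stays fixed. Such a move cannot lower $J$ by more than $3\kappa H^2$. For a given configuration put
$$
\lambda=\lambda(\xi,S),\qquad y=2M(1+\lambda/n),\qquad \phi(k)=u(k)-\lambda k^2-yk.
$$
A direct calculation from \eqref{lambda} gives
\begin{equation}\label{Yid}
Y(\xi)=y+2(n+\lambda)\bar k.
\end{equation}

\begin{lemm}\label{exchange}
Let $R>A/100$ and $\lambda=O(1)$. Suppose that $R/2\le\xi\le2R$ and $D\le R^2/2$ before and after a move. Then $\Delta\xi=-\Delta S/\nu+O(|\Delta D|/R)$ and
$$
\Delta J=\sum\Delta\phi(k_i)+(\Delta S)^2+O\Bigl(|\Delta\xi|\bigl(H(R)+|\Delta S|+|\Delta\xi|\bigr)+(\Delta S)^2/\nu\Bigr).
$$
\end{lemm}
\begin{proof}
The first formula follows from the second form of \eqref{radius}. The first form gives
$$
2(\xi-M/n)\Delta\xi=-\sum\Delta(k_i^2)-2M\Delta S/n-(\Delta\xi)^2+(\Delta M)^2/n.
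$$
Insert this in
$$
\Delta J=(\Phi'(\xi)+2M)\Delta\xi+\sum\Delta u(k_i)-2M\Delta S+(\Delta M)^2+O\bigl(H|\Delta\xi|+(\Delta\xi)^2\bigr)
$$
and use $\Delta M=\Delta\xi-\Delta S$.
\end{proof}

\subsection{Small and intermediate radii}
In this subsection $H=1$ and no control frequencies occur. Let $m_0\ge m_1\ge\cdots$ be the numbers $\max(1,|x_i|)$ for the nonzero entries of a vector. Put $s=\sum_{i\ge1}m_i$ and $r=(\sum_{i\ge0}m_i^2)^{1/2}$. Then
\begin{equation}\label{ms}
R\le r,\qquad |M|\ge m_0-s,\qquad r-m_0=\sum_{i\ge1}\frac{m_i^2}{r+m_0},\qquad r+m_0\ge(1+\sqrt2)m_i\ \ (i\ge1).
\end{equation}

\begin{lemm}\label{small}
Put $\Omega(R)=w(R/\gamma)+R^2/\gamma^2$. There is $c=c(\nu)>0$ such that every labelled vector of radius $0<R\le A/100$ with at least two nonzero entries satisfies $U\ge\Omega(R)+c$, unless it is a permutation of the basic vector $(1,-1,0,\dots,0)$. In particular $W(R)=\Omega(R)$, and this value is attained with all slots zero.
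\end{lemm}
\begin{proof}
We may assume $U\le\Omega(R)+1$. Then $M=O(A)$ and $\sum x_i^2=R^2+o(1)$. On $[1,\infty)$ we have $F=AF_0+O(1)$, where $F_0$ is linear between $F_0(1)=1$ and $F_0(\sqrt2)=2$ and has slope $2.7$ afterwards.

Suppose first that $m_0\ge\sqrt2$. Then $r+m_0\ge\sqrt3+\sqrt2$, so for $i\ge1$
$$
\frac{2.7m_i^2}{r+m_0}\le\min(0.86m_i^2,\,1.12m_i)\le0.86F_0(m_i).
$$
Also $w(R/\gamma)-u(m_0)\le2.7A(r-m_0)+O(s)$ and $R^2/\gamma^2-M^2\le3m_0s+o(1)\le0.04As$. Hence $U-\Omega(R)\ge(0.1A-O(1))s$.

Now suppose that $m_0<\sqrt2$. Let $j\ge2$ be the number of nonzero entries and $d=\sum(m_i-1)$. Since $\partial r/\partial m_i\le\sqrt{2/3}$, we have $r\le\sqrt j+0.82d$. By \eqref{b2}, $\Omega(\sqrt2)=2\Phi(1)+\mu(b_2)$. This value bounds $\Omega$ on $(0,\sqrt2]$, and $\Omega$ has slope at most $2.73A$ on $[\sqrt2,A/100]$. On the other hand,
$$
U\ge j\Phi(1)+2.4Ad+M^2+{\sum}'\mu(x_i),
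$$
where $\sum'$ runs over the corrections. As $\sqrt j-\sqrt2\le0.32(j-2)$, we obtain
$$
U-\Omega(R)\ge0.1A(j-2)+M^2+{\sum}'\mu(x_i)-\mu(b_2).
$$
This is at least $\mu(\sqrt2)-\mu(b_2)>0$, unless $j=2$ and the two entries are basic and opposite.
\end{proof}

Put $t_1(\xi)=\xi-\Phi(1)/2+(\Phi'(\xi)+A)/(4\xi)$. Define $\tilde t(\xi)$ to be $0$ for $\xi\le A/10$, $\max(t_1(\xi),0)$ for $A/10<\xi<A^2$, and $t(\xi)$ for $\xi\ge A^2$.

\begin{lemm}\label{middle}
A good configuration of radius $A/100<R\le\nu/2$ has $\xi\ge A/101$. Either it is a channel configuration whose index satisfies $|\iota-\tilde t(\xi)|\le0.6$, or $J\ge W(R)+\mu(1)$.
\end{lemm}
\begin{proof}
\emph{Step 1: one entry dominates.} The function $\Theta(x)=\min_{v\ge0}(Av+(x-v)^2)$ is increasing and $A$-Lipschitz on $[0,\infty)$. Take $\lfloor(R-A/2)_+\rfloor$ slots equal to $1$ and the others zero. Then $\xi=R+O(1)$, and so $W(R)\le\Phi(R)+\Theta(R)+O(R)$. Since $\sum q(m_i)\ge q(R)$, a good configuration satisfies
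\begin{equation}\label{mid1}
\sum_{i\ge1}F(m_i)+M^2\le F(R)-F(m_0)+\Theta(R)+O(R).
\end{equation}
In particular $s=O(R)$ and $M^2=O(AR)$. Using $As+M^2\ge\Theta(m_0)$ and \eqref{ms}, we get
$$
\sum_{i\ge1}\Bigl(F(m_i)-Am_i-\frac{3.7Am_i^2}{r+m_0}\Bigr)\le O(R).
$$
A term with $m_i\ge20$ is at least $(1.6-1.54)Am_i$. A term with $m_i<20$ is at least $-O(m_i)$. So the $m_i\ge20$ with $i\ge1$ have sum $O(R/A)$. Consequently
$$
|k_i|=O(R/A),\qquad \sum k_i^2=O(R^2/A),\qquad \xi=R+O(R/A),\qquad\lambda=O(1).
$$
Now \eqref{mid1} gives $s\le R+O(R/A)\le0.6\nu$, so some slot is zero. Lemma~\ref{exchange} applies to all the moves below.

\emph{Step 2: the slots are $0$ or $1$.} Put $\delta_0=3\kappa+O(1/A)$. The moves $0\to\pm1$ show that
\begin{equation}\label{mid2}
|y|\le\Phi(1)-\lambda+1+\delta_0.
\end{equation}
Hence $M=O(A)$ and $\lambda=q'(\xi)/(2\xi)+O(A/R)$. Consider a slot $k>0$ other than the basic slot $1$. Negative slots are treated in the same way, with $-y$ in place of $y$.

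If $k\ge2$, replace $k$ and a zero slot by the ordinary slot $k-1$ and the basic slot $1$. Since $q'(x)/x$ decreases and $k=O(R/A)$, we have $2\lambda(k-1)\le q(k)-q(k-1)+O(1)$. So $\Delta J\le-1.4A+O(1)$, which is impossible.

If $1\le k<2$, the move $k\to1$ lowers $J$ by at least $A(k-1)$, and by a further $\mu(k)$ if $k$ is a correction. If $k<1$ and $y>A/2$, the same move lowers $J$ by at least $\mu(k)$. If $k<1$ and $y\le A/2$, the move $k\to0$ lowers $J$ by $A/2-O(1)$. In each of these cases $J\ge W(R)+\mu(1)$.

We may therefore assume that all slots are basic and equal to $0$ or $\pm1$. If a slot $\pm1$ occurs, then moving it to zero shows that
\begin{equation}\label{mid3}
\pm y\ge\Phi(1)-\lambda-1-\delta_0.
\end{equation}
A slot $-1$ would force $M<0$, hence $S>0$, hence a slot $+1$. This contradicts \eqref{mid3}. So the slots form the channel $\iota=S$.

\emph{Step 3: the index.} We have $y=2(\xi-\iota)+o(1)$. Suppose that $\iota=0$ and that $A-2\xi$ exceeds a large absolute constant. Then $t_1(\xi)<0$. In all other cases \eqref{mid2} and \eqref{mid3} give $2M=A+O(1)$, so $\lambda=(\Phi'(\xi)+A)/(2\xi)+O(1/A)$. The same two inequalities then yield
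$$
|\iota-\max(t_1(\xi),0)|\le\tfrac12+\delta_0.
$$
Finally, $t_1<0$ on $[A/101,A/10]$. For $\xi\ge A^2$ in the present range $k_*(\xi)$ lies in the first cell, and both $t_1(\xi)$ and $t(\xi)$ equal $\xi-\Phi(1)/2+O(1/A)$.
\end{proof}

\subsection{Large radii}
In this subsection $\beta,p,H,G$ are evaluated at $R$. Let $\mu_i$ be $0$, $\mu(k_i)$ or $\frac34\mu(k_i)$, according as the slot $k_i$ is basic, ordinary or control.

\begin{lemm}\label{large}
A good configuration of radius $R>\nu/2$ satisfies $\xi=(1+o(1))R$, $\bar k=(1+o(1))R/\nu$ and $k_i=\bar k+O(G)$. There are a cell $C\ni k_*(\xi)$ and points $z_i\in(P\cup Z)\cap C$ with $\sum|k_i-z_i|\le\kappa H$ such that $\iota=\sum\ind z_i$ satisfies $|\iota-t(\xi)|\le0.6$ and
\begin{equation}\label{gap}
J\ge W(R)+\sum\pi(z_i)-\Pi(\iota)+\sum\mu_i-\ngl.
\end{equation}
Suppose in addition that $\xi\in P$ has a remote parent and that some slot is a correction. Then either the configuration is a control configuration of $\xi$, or there is a control configuration of $\xi$ with the same radius whose value of $J$ is smaller by at least $\eta H^2/2$.
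\end{lemm}
\begin{proof}
\emph{Step 1: one entry dominates.} The configuration with $\xi=\gamma R$ and all slots ordinary and equal to $\gamma R/\nu$ has $M=0$. By \eqref{q} it shows that
$$
W(R)\le q(R)+O(\beta R^2/\nu+AR+\nu HG)=q(R)+O_*(\beta R^2/\nu).
$$
For a good configuration put $r^2=\xi^2+\sum k_i^2=R^2+M^2/n$. Since $L$ decreases,
$$
J\ge q(r)+\sum k_i^2\bigl(L(k_i)-L(r)\bigr)+M^2.
$$
So $M=o(R)$. As $k_i^2\le r^2/2$, we have $L(k_i)-L(r)\ge\beta/(2\log\nu)$. Therefore $\sum k_i^2=O_*(R^2\log\nu/\nu)$. It follows that $|k_i|\le R\nu^{-1/3}$, that $\xi$ and $S$ are $(1+o(1))R$, and that $\lambda=O(1)$.

\emph{Step 2: the slots are close together.} Move one slot by $\pm G$. By Lemma~\ref{exchange} and the bound $u-\Phi=O(HG)$,
\begin{equation}\label{stat}
\Phi'(k_i)-2\lambda k_i-y=O(G).
\end{equation}
For $|k|\le R\nu^{-1/3}$ we have $\Phi'(k)-2L(R)k=o(\beta R)$; to see this, treat $|k|\le\sqrt R$ and $|k|>\sqrt R$ separately. By \eqref{lambda}, $\lambda=L(R)+o(\beta)+O(|M|/R)$. Thus \eqref{stat} gives $M=o(\beta R)$, and then $\lambda=L(R)+o(\beta)$.

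For $|k|\le R\nu^{-1/3}$ we have $g(R)-g(k)\ge\frac12$. So \eqref{q} shows that $\Phi(k)-\lambda k^2$ has second derivative at least $\beta/2$ in this range. If two slots are at a distance $d\ge4G$, move each by $G$ towards the other. Then $\Delta S=0$, $\Delta\xi=O(Gd/R)$, and
$$
\Delta J\le-\tfrac12\beta G(d-G)+O(HG)+o(\beta Gd).
$$
Hence $d=O(H/\beta)=O(G)$.

Write $k_*=k_*(\xi)$ and $S_*=\nu k_*$. By \eqref{Yid} and \eqref{stat}, $Y(\xi)=K'(\bar k)+2n\bar k+O(G)$. Since $K$ is convex, $S-S_*=O(G)$.

\emph{Step 3: a local formula for $J$.} For every cell $C'=[b,b']$ within $O(G)$ of $\bar k$, the difference $\lambda-\lambda_{C'}$ is negligible. Indeed, if $\bar k\le\log\nu$, then $G$ is bounded and both numbers are $\varepsilon/2+o(1)$. If $\bar k>\log\nu$, then $(\xi,S)$ is within $O(\nu G)$ of $(X(b),\nu b)$, and the partial derivatives of $\lambda(\cdot,\cdot)$ there are $O(1/R)$. The difference is then $O(G/\bar k)=\ngl$.

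Put $y_*=Y(\xi)-2nk_*\in\partial K(k_*)$. For $k=k_*+O(G)$ it follows that
$$
K(k)-K(k_*)-y_*(k-k_*)-\lambda(k-k_*)^2=\chi(k)+\ngl.
$$
Here $\chi\ge0$ is convex and piecewise linear, vanishes at $k_*$, and has the same jumps of slope as $K$. By Lemma~\ref{K} there is a cell $C\ni k_*$ with $\chi\ge9H\dist(\cdot,C)$. If $k_*$ is an endpoint, we take the adjacent cell on which $\chi$ is less steep. Otherwise $\chi=0$ on $C$. Put $e=u-K\ge0$, $\alpha=(n+\lambda)/\nu$, and
$$
E=\alpha(S-S_*)^2+\sum\bigl(\chi(k_i)+e(k_i)\bigr).
$$
We keep $\alpha$, $S_*$ and $\chi$ fixed during the following moves. By \eqref{Yid}, $\phi(k)$ equals $\chi(k)+e(k)+2\alpha(S-S_*)k+\ngl$ up to an additive constant.

Let $l$ be the number of slots which are not basic endpoints of $C$. Replace the slots by new ones in $C$, all but at most $r_0$ of which are basic endpoints, with $\Delta S=O(G)$. Comparing the two sums shows that only $O(p(l+r_0))$ slots have to change. Thus $\Delta D=O(pG^2(l+r_0))$. Since $l\le\nu<2R$, Lemma~\ref{exchange} gives
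\begin{equation}\label{local}
\Delta J=\Delta E+O\bigl(|\Delta S|(H+|\Delta S|)/\nu\bigr)+(l+1)\ngl.
\end{equation}

\emph{Step 4: rounding.} Apply \eqref{local} to the channel in $C$ whose sum is nearest to $S_*$, at a distance $d_*\le h_C/2$. The function $\chi$ vanishes on its slots. Each of the $l$ slots contributes at least $\eta H^2/2$ to $E$, so the error in \eqref{local} is $o(E+H^2)$. By \eqref{Pi} and goodness,
\begin{equation}\label{Eup}
E\le\alpha d_*^2+4\kappa H^2\le0.37H^2.
\end{equation}
Adjacent nodes are at least $0.4H$ apart. Hence all basic slots lie in $C$, and we put $z_i=k_i$ for them. Each correction $k_i$ is within $0.04H$ of a point $z_i\in(P\cup Z)\cap C$. With $\theta=\sum|k_i-z_i|$, and since $l=O(1/\eta)$, we have
\begin{equation}\label{esum}
\sum e(k_i)\ge\sum\pi(z_i)+\sum\mu_i+10H(k_*)\theta-\ngl.
\end{equation}
Moreover $\sum z_i=S_\iota$ and $|S_\iota-S_*|\le0.66H$. Therefore
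\begin{equation}\label{Elow}
E\ge\alpha(S_\iota-S_*)^2+\sum\pi(z_i)+\sum\mu_i+8H\theta-\ngl.
\end{equation}
Comparison with \eqref{Eup} gives $\theta\le\kappa H$ and $|\iota-t(\xi)|=|S_\iota-S_*|/h_C\le0.6$. If $k_*$ is an endpoint, it gives $S_\iota=S_*$. So $\chi$ vanishes on the channel $\iota$ in every case. Now apply \eqref{local} to this channel, for which $|\Delta S|\le\theta$. Together with \eqref{Elow} this proves \eqref{gap}.

\emph{Step 5: control configurations.} Under the additional hypotheses, $C$ is the parent of $\xi$ and $\iota=\iota(\xi)$. Both our configuration and the control configurations of $\xi$ have $D=O(\nu G^2)$. By \eqref{radius} and continuity, one of the latter has radius $R$, and its parameter is
$$
s=S-S_\iota+O(\nu^2G^2/R)=S-S_\iota+\ngl.
$$
Here we used $R\ge\nu^4$. Since $|s|\le\theta+\ngl$, its control slot is allowed and has $e\le\frac34\mu(k_*)+10H(k_*)\theta+\ngl$. By \eqref{local} and \eqref{esum}, passing to this control configuration lowers $J$ by at least
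$$
\sum\pi(z_i)+\sum\mu_i-\tfrac34\mu(k_*)-\ngl.
$$
This is at least $\eta H^2/2$, unless one slot is a control frequency and all the others are basic endpoints of $C$. In that case the index sum $\iota(\xi)$ forces the hole to be $z(\xi)$. So our configuration is a control configuration of $\xi$.
\end{proof}

\subsection{The dominant vectors}
Put $\iota(x)=0$ for the nodes of index $1,2,3$, and $\iota(x)=\iota(z)$ for a control frequency $x$ near a hole $z>0$. We call a labelled vector \emph{special} if, up to order and a common sign, it is a configuration of one of the following types:
\begin{enumerate}[(A)]
\item $\xi$ is ordinary, and the slots form a channel $\iota$ with $|\iota-\tilde t(\xi)|\le0.6$;
\item $\xi$ is basic or control, and the slots are basic and nonnegative with index sum $\iota(\xi)$;
\item a control configuration;
\item the basic vector $(1,-1,0,\dots,0)$.
\end{enumerate}
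Let $\widetilde W(R)$ be the minimum of $W(R)$ and of the weights $U$ of the finitely many control configurations of radius $R$.

\begin{prop}\label{key}
For every $R>0$ some vector of type {\rm(A)} or {\rm(C)} has radius $R$ and weight $\widetilde W(R)$. There is $c=c(\nu)>0$ such that every non-special labelled vector of radius $R>0$ satisfies
$$
U(\bx)\ge\widetilde W(R)+c\log\bigl(2+\max|x_i|\bigr).
$$
\end{prop}
\begin{proof}
Write the vector as a configuration. If $\xi>2R+1$, then $M^2\ge\frac34n\xi^2$, while $W(R)\le\Omega(R)=O(A\xi^2)$. So we may assume $\xi\le2R+1$.

For fixed $\nu$ the function $H$ eventually grows exponentially in $g$, whereas $p$ and $\log(2+R)$ grow polynomially in $g$. It therefore suffices to show that $U-\widetilde W(R)\ge c\tau(R)$.

For $R\le A/100$ this follows from Lemma~\ref{small}, because vectors with one nonzero entry are of type (A) or (B). Let $R>A/100$. If the configuration is not good, then $U\ge J-\mu(\xi)\ge W(R)+\kappa H^2/2$. So assume that it is good.

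If $\xi$ is basic or control, then $|t(\xi)-\iota(\xi)|<0.3$. Thus $\iota(\xi)$ is the only integer within $0.6$ of $t(\xi)$. For $R\le\nu/2$, Lemma~\ref{middle} now shows that a non-special vector has $U\ge W(R)+\mu(1)-\mu(A^2)$.

Let $R>\nu/2$ and apply Lemma~\ref{large}. Suppose that all slots are basic. If $\xi$ is basic or control, the vector is of type (B). If $\xi$ is ordinary, then either the vector is of type (A), or \eqref{gap} and the choice of penalties give the claim.

Suppose finally that some slot $k_i$ is a correction. There are three cases.
\begin{itemize}
\item $\xi$ is a correction. By \eqref{gap} and \eqref{Pi}, $J\ge W(R)+\mu(\xi)/2$. So $U\ge W(R)+\mu(\xi)/4$.
\item $\xi$ is basic and its parent is not remote. The parent contains no holes, so $\sum\pi(z_i)\ge\Pi(\iota)$ and $k_i$ is ordinary. Also $H=1$ and $g(\xi)-g(k_i)\ge\frac12$. Hence
$$
U-W(R)\ge\mu(k_i)-\mu(\xi)-\ngl\ge\kappa/(3g(\xi)^2).
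$$
\item $\xi$ is basic and its parent is remote. By the last part of Lemma~\ref{large}, either the vector is of type (C) or $U\ge\widetilde W(R)+\eta H^2/2$.
\end{itemize}
This proves the inequality. Applied with $\xi$ ordinary, it shows that only vectors of type (A) come arbitrarily close to the infimum $W(R)$. There are finitely many of these with radius $R$ and bounded weight, so the infimum is attained.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $n$ so large that Proposition~\ref{key} holds. Nothing in Sections 3 and 4 depends on $N$. For $x\in P$ put
$$
a_0(x)=i^{\ind x}e^{-Nu(x)}\quad(x\ne\pm b_2),\qquad a_0(\pm b_2)=-\frac\nu2e^{-N\Phi(b_2)},
$$
and let $a_0=0$ off $P$. Thus $a_0(0)=1$, and $a_0(x)$ is always a positive multiple of $i^{\ind x}$ on $P$.

For each $R>0$ fix a \emph{designated} vector of type (A) or (C) with radius $R$ and weight $\widetilde W(R)$. It contains exactly one correction. Denote the modulus of this correction by $\zeta_R$ and its weight by $u_R$. For a real function $v\in\ell^1((0,\infty))$ put
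\begin{equation}\label{ansatz}
a=a_0+\sum_{R>0}v(R)e^{-Nu_R}\bigl(\omega_R\mathbf 1_{\{\zeta_R\}}+\overline{\omega_R}\,\mathbf 1_{\{-\zeta_R\}}\bigr).
\end{equation}
In type (A) with channel $\iota$, the number $\omega_R$ is a real multiple of $i^\iota$. In type (C) with hole $z$, it is a real multiple of $i^{\ind z+1}$.

Insert \eqref{ansatz} in \eqref{T} and expand. The expansion converges absolutely, and each term belongs to a labelled vector. Changing all signs conjugates the term, so purely imaginary terms cancel in pairs.

The designated term for $R$ is real. This is clear in type (A). In type (C) it is a real multiple of $i^{\ind x-\iota(x)-1}$, and the exponent is even. We can therefore normalize $\omega_R$, with $|\omega_R|\le1$, so that this term, its permutations and their negatives add up to $v(R)e^{-N\widetilde W(R)}$.

We claim that all the other special terms cancel.
\begin{enumerate}[(A)]
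\item Suppose that the ordinary entry comes from the summand $R$ of \eqref{ansatz}, whose designated channel is $\iota_0$. Both $\iota$ and $\iota_0$ are within $0.6$ of $\tilde t(\zeta_R)$. So either the term is designated, or $|\iota-\iota_0|=1$ and the term is imaginary.
\item For a basic $\xi\ne b_2$ the term is a real multiple of $i^{\ind\xi-\iota(\xi)}$. For a control entry near $z$ it is a real multiple of $i^{\ind z+1-\iota(z)}$. Both exponents are odd. For $\xi=b_2$ there are $2n$ terms of radius $\sqrt2$, and by \eqref{b2} their sum is $-n\nu e^{-2N\Phi(1)}$.
\item By Proposition~\ref{nodes}(ii), the control slot determines the whole control configuration. So every term of this type is designated.
\item These terms have radius $\sqrt2$ and sum $n\nu e^{-2N\Phi(1)}$. They cancel the remaining terms of type (B).
\end{enumerate}
Consequently
$$
e^{N\widetilde W(R)}\,T_a(R)=v(R)+\mathcal N(v)(R)\qquad(R>0),
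$$
where the real function $\mathcal N(v)$ collects the non-special terms. By Proposition~\ref{key}, a term of $\mathcal N(v)$ which involves the summands $R_1,\dots,R_j$ of \eqref{ansatz} has modulus at most
$$
n^n\,|v(R_1)\cdots v(R_j)|\prod_{i=1}^n(2+|x_i|)^{-cN/n}.
$$
Each term contributes to a single radius. The points of $P$ are at least $0.4$ apart, so $\sum_{x\in P}(2+|x|)^{-cN/n}\to0$ as $N\to\infty$. Hence $\mathcal N$ is a sum of multilinear maps of degrees $0,\dots,n$ on $\ell^1((0,\infty))$ whose norms tend to zero. For large $N$ the map $-\mathcal N$ is a contraction of the closed unit ball. Its fixed point $v$ gives $T_a(R)=0$ for all $R>0$.

Every labelled frequency $x\ne0$ has $u(x)\ge A\max(1,|x|)$. Therefore
$$
\sum_{x\ne0}|a(x)|\,e^{\sqrt{2nN}\,|x|/\delta}\longrightarrow0\qquad(N\to\infty).
$$
Since $u\ge q$, this sum is also finite for every $\delta>0$ when $N$ is fixed. For large $N$, Lemma~\ref{fourier} thus yields a density $f$ with properties (i) and (ii). Its variance is $\E Q_n/(n-1)=1$.

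It remains to see that $f$ is not normal. A correction at the frequency $1$ has channel $0$ and is real, so $\operatorname{Im}a(1)=e^{-N\Phi(1)}\ne0$. Hence $f/\varphi$ is not constant. It is also bounded away from $0$ and $\infty$, which is impossible for a normal density other than $\varphi$.
\end{proof}

\section{Concluding Remarks}

In the free setting no analysis of this kind is needed, because the odd cumulants drop out of the equations. This depends on only two features of the sample variance, and the main theorem of \cite{EL} is the case $b_{ij}=\delta_{ij}-1/n$ of the following statement. The use of cactus graphs in its proof is due to Perales \cite{P}.

\begin{prop}
Let $[b_{ij}]$ be a real orthogonal projection of order $n$ and rank $r\ge1$, with zero row sums and constant diagonal. Let $X_1,\dots,X_n$ be free copies of a bounded self-adjoint $X$ of variance $\sigma^2$. Then $T=\sum b_{ij}X_iX_j$ has the free $\chi^2$-distribution, with free cumulants $K_m(T)=r\sigma^{2m}$, if and only if $K_{2m}(X)=0$ for all $m\ge2$.
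\end{prop}
\begin{proof}
To a noncrossing partition $\pi$ of $\{1,\dots,2m\}$ attach the graph whose vertices are the blocks and whose edges are the pairs $(2j-1,2j)$. The formula for cumulants of products \cite[Theorem~11.12]{NS} gives $K_m(T)=\sum c(\pi)K_\pi(X)$, summed over the $\pi$ with connected graph. Here $c(\pi)$ is the sum, over all labellings of the vertices by $1,\dots,n$, of the product of the $b_{ij}$ along the edges.

The graph is plane with every edge on the outer face, so it is a cactus. A pendant cycle contributes the factor $r/n$, and a pendant edge the factor $0$. Thus $c(\pi)=0$ unless all blocks are even. Exactly one pair partition has a connected graph, and for it $c(\pi)=r$. For the one-block partition $c(\pi)=n(r/n)^m\ne0$. The claim follows by induction on $m$.
\end{proof}

Theorem~\ref{main} disproves Conjecture~\ref{conj}, but it does not decide every sample size, and we have not estimated $n_0$.

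\begin{problem}
Does Conjecture~\ref{conj} fail for every $n\ge3$?
\end{problem}

We expect the range $3\le n\le6$ to require a different construction. At large radii our weights favour the zero-sum directions $\theta$ of least entropy $-\sum\theta_i^2\log\theta_i^2$. The direction of $(n-1,-1,\dots,-1)$ has smaller entropy than that of $(1,-1,0,\dots,0)$ only for $n\ge7$. The latter direction contributes the positive terms $|a(x)|^2$, which cannot cancel against their conjugates. The same two directions compete in the inequality conjectured by Holevo and Utkin \cite{HU} and proved by Zhang \cite{Z} and Arulandu \cite{A}.

\begin{thebibliography}{99}
\bibitem{A} A. Arulandu, \emph{Resolving the edge of a quantum pyramid}, arXiv:2606.14698.
\bibitem{BCG} S. G. Bobkov, G. P. Chistyakov and F. G\"otze, \emph{Strictly subgaussian probability distributions}, Electron. J. Probab. \textbf{29} (2024).
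\bibitem{B} L. Bondesson, \emph{The sample variance, properly normalized, is $\chi^2$-distributed for the normal law only}, Sankhy\=a Ser. A \textbf{39} (1977), 303--304.
\bibitem{EL} W. Ejsmont and F. Lehner, \emph{Sample variance in free probability}, J. Funct. Anal. \textbf{273} (2017), 2488--2520; arXiv:1607.06586.
\bibitem{EL2} W. Ejsmont and F. Lehner, \emph{Sums of commutators in free probability}, J. Funct. Anal. \textbf{280} (2021); arXiv:2002.06051.
\bibitem{GK} N. N. Golikova and V. M. Kruglov, \emph{A characterisation of the Gaussian distribution through the sample variance}, Sankhy\=a A \textbf{77} (2015), 330--336.
\bibitem{HU} A. S. Holevo and A. V. Utkin, \emph{A conjecture on a tight norm inequality in the finite-dimensional $l_p$}, arXiv:2603.24017.
\bibitem{KLR} A. M. Kagan, Yu. V. Linnik and C. R. Rao, \emph{Characterization problems in mathematical statistics}, Wiley, New York, 1973.
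\bibitem{NS} A. Nica and R. Speicher, \emph{Lectures on the combinatorics of free probability}, Cambridge University Press, 2006.
\bibitem{P} D. Perales, \emph{On the anti-commutator of two free random variables}, arXiv:2101.09444.
\bibitem{R74} H. Ruben, \emph{A new characterization of the normal distribution through the sample variance}, Sankhy\=a Ser. A \textbf{36} (1974), 379--388.
\bibitem{R75} H. Ruben, \emph{A further characterization of normality through the sample variance}, Sankhy\=a Ser. A \textbf{37} (1975), 72--81.
\bibitem{Z} H. Zhang, \emph{Proof of the Holevo--Utkin conjecture on sharp $\ell_p$ norms for zero-sum vectors}, arXiv:2605.05243.
\end{thebibliography}

\end{document}
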